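\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\gr}{gr}
\newcommand{\I}{\operatorname{Av}^I}

\title{Growth Rates of 1324-Avoiding and 4231-Avoiding Involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Of the eight Wilf classes of involutions avoiding a pattern of length $4$, only $\I(1324)$ and $\I(4231)$ have not been enumerated. We prove that both have growth rate exactly $\sqrt{\gr(\Av(1324))}$. This confirms the growth rate conjectured by Bean, Guttmann, and Pantone for the first class and disproves their conjecture that the second grows faster. We then use the same method to raise the lower bound on $\gr(\Av(1324))$ from $10.412$ to $100/9>11.11$, and to prove that neither $\I(1324)$ nor $\Av(1324)$ has a D-finite generating function.
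\end{abstract}

\section{Introduction}

A permutation $\pi$ \emph{contains} the pattern $\sigma$ if some subsequence of $\pi$ has the same relative order as $\sigma$, and otherwise it \emph{avoids} $\sigma$. We picture $\pi$ by its plot, the set of points $(i,\pi(i))$, so that the \emph{involutions} are the permutations with a symmetric plot. We write $\Av(\sigma)$ for the permutations avoiding $\sigma$ and $\I(\sigma)$ for the involutions among them, with a subscript $n$ to select those of length $n$. The \emph{growth rate} $\gr$ of such a set is the limit of the $n$th roots of its counting sequence, when this limit exists. A power series is \emph{D-finite} if it satisfies a nonzero linear differential equation with polynomial coefficients. Every algebraic series is D-finite.

Throughout, we let
\[
b_n=|\Av_n(1324)|=|\Av_n(4231)|\qquad\text{and}\qquad L=\gr(\Av(1324)).
\]
The sequence $b_n$ is supermultiplicative, so $L$ exists and $b_n\le L^n$~\cite{arratia}, and $L$ is finite~\cite{mt}. Bevan, Brignall, Elvey Price, and Pantone~\cite{bbep} proved that $10.271\le L\le 13.5$. These bounds were recently improved to $L\ge 10.412263$ by Norton~\cite{norton} and to $L\le 13.167248$ by Brignall~\cite{brignall}. From fifty terms, Conway, Guttmann, and Zinn-Justin~\cite{cgz} estimated that $L\approx 11.60$ and that $b_n/L^n$ decays like a stretched exponential. By a result of Garrabrant and Pak~\cite{gp}, such decay would rule out a D-finite generating function, but this conclusion has remained a conjecture.

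The involutions avoiding one pattern of length $4$ fall into eight Wilf classes. Bean, Guttmann, and Pantone~\cite{bgp} found algebraic generating functions for $\I(2431)$ and $\I(3421)$, leaving only $\I(1324)$ and $\I(4231)$ unsolved. B\'ona, Homberger, Pantone, and Vatter~\cite{bhpv} had shown that $\I(4231)$ has a growth rate and that the upper growth rate of $\I(1324)$ lies between $\sqrt L$ and $4.84$. On numerical evidence, Bean, Guttmann, and Pantone conjectured that $\gr(\I(1324))=\sqrt L$, as part of their Conjecture~3, and that $\gr(\I(4231))$ is strictly larger, their Conjecture~7. We prove the first statement and disprove the second.

\begin{theorem}\label{thm:equal}
We have $\gr(\I(1324))=\gr(\I(4231))=\sqrt L$. More precisely, for all $n\ge1$,
\[
b_{\lfloor n/2\rfloor}\le|\I_n(4231)|\le L^{n/2}
\qquad\text{and}\qquad
b_{\lfloor n/2\rfloor}\le|\I_n(1324)|\le (n+2)^3L^{n/2}.
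\]
\end{theorem}

The proof embeds both classes in a larger family of arc diagrams, which we call \emph{dotted ladders}. This family also gives new information about $\Av(1324)$ itself.

\begin{theorem}\label{thm:lower}
We have $L>100/9$. Hence $\I(1324)$ and $\I(4231)$ have growth rate greater than $10/3$.
\end{theorem}

\begin{theorem}\label{thm:dfinite}
For every constant $B$, we have $b_n=O(L^nn^{-B})$ and $|\I_n(1324)|=O(L^{n/2}n^{-B})$. The generating functions of $\Av(1324)$ and $\I(1324)$ are not D-finite.
\end{theorem}

Section~\ref{sec:ladders} develops dotted ladders, and Sections~\ref{sec:growth}, \ref{sec:lower}, and~\ref{sec:dfinite} prove the three theorems in order. Table~\ref{table} updates the growth rates collected in~\cite{bgp}.

\begin{table}[ht]
\centering\small
\begin{tabular}{lcccccccc}
\hline
pattern&2431&2341&1342&3421&1234&2413&1324&4231\\\hline
growth rate&2.530&2.540&2.618&2.659&3&3.146&$\sqrt L$&$\sqrt L$\\
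D-finite&yes&yes&yes&yes&yes&yes&no&open\\\hline
\end{tabular}
\caption{Involutions avoiding a pattern of length $4$. The first six columns are taken from~\cite{bgp}. Theorem~\ref{thm:lower} and~\cite{brignall} give $3.333<\sqrt L<3.629$.}
\label{table}
\end{table}

\section{Dotted ladders}\label{sec:ladders}

\subsection{Definitions}

Consider a finite linearly ordered set of \emph{vertices}, some pairs of which are joined by \emph{arcs}, with no vertex on two arcs. An arc $\alpha$ has an \emph{opener} $o(\alpha)$ and a \emph{closer} $c(\alpha)>o(\alpha)$. A vertex on no arc is a \emph{dot}. We write $\alpha\subset\alpha'$, and say that $\alpha'$ \emph{encloses} $\alpha$, if $o(\alpha')<o(\alpha)$ and $c(\alpha)<c(\alpha')$. The two arcs are then \emph{nested}, and they determine two \emph{spans}: the opener span $[o(\alpha'),o(\alpha)]$ and the closer span $[c(\alpha),c(\alpha')]$.

A \emph{dotted ladder} is such a diagram together with a partition of its vertices into consecutive, possibly empty, intervals $V_i$ ($i\in\mathbb Z$), called \emph{layers}. We require that every arc runs from some $V_i$ to $V_{i+1}$, in which case it belongs to \emph{cell} $i$, and that the following conditions hold.
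\begin{itemize}
\item[(L1)] Any two arcs enclosed by a common arc are nested.
\item[(L2)] There are no arcs $\alpha\subset\alpha'$ and $\beta\subset\beta'$ with $o(\alpha')<c(\beta)<o(\alpha)<c(\beta')$.
\item[(L3)] No dot lies in a span.
\end{itemize}
A \emph{ladder} is a dotted ladder with no dots. Nested arcs belong to the same cell, so every span lies within one layer. Ladders are a way of drawing the staircase griddings of~\cite{bbep}, and (L2) is the domino condition of that paper. The dots are the new ingredient.

Three operations preserve dotted ladders. A \emph{shift} adds a constant to all layer indices. The \emph{mirror image} reverses the order of the vertices and sends layer $i$ to layer $1-i$. The \emph{concatenation} $DE$ has as its $i$th layer the $i$th layer of $D$ followed by that of $E$; no arc of $D$ is nested with an arc of $E$.

\subsection{Ladders and permutations}

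\begin{lemma}\label{lem:avoid}
The involution whose cycles are the arcs of a ladder avoids $4231$. At most $b_N$ ladders with $2N$ vertices have any given list of layer sizes.
\end{lemma}

\begin{proof}
Each arc $\alpha$ gives an \emph{upper} entry $(o(\alpha),c(\alpha))$ and a \emph{lower} entry $(c(\alpha),o(\alpha))$. Because arcs join consecutive layers, a lower entry is never above and to the left of an upper entry. Suppose that $p_4p_2p_3p_1$ is an occurrence of $4231$. If $p_2$ and $p_3$ are upper, then so is $p_4$, and its arc violates (L1). If both are lower, the arc of $p_1$ does the same. Otherwise $p_4$ is upper and $p_1$ is lower. If $p_2$ is upper, the four values violate (L2), and if $p_3$ is upper, the four positions do.

The $N$ entries whose positions lie in odd layers therefore form a member of $\Av_N(4231)$. Together with the layer sizes, this permutation determines the ladder.
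\end{proof}

In the other direction we use a variant of the greedy gridding of~\cite{bbep}. Let $\tau\in\Av(4231)$, and suppose that its first $k$ entries avoid $312$. Let $V_0$ be the first $k$ columns of its plot. If $V_i$ consists of columns, let $V_{i+1}$ be the unused rows that are no higher than the highest entry in those columns. If $V_i$ consists of rows, let $V_{i+1}$ be the unused columns that are no further right than the rightmost entry in those rows. Stop at the first empty layer, and order each layer in the natural way.

The used rows and columns hold a summand $\tau_1$ of a sum $\tau=\tau_1\oplus\rho$. The row and column of each entry of $\tau_1$ lie in consecutive layers, and we join them by an arc. The resulting diagram $G(\tau,k)$ determines $\tau_1$, and each nonempty layer after $V_0$ ends with a closer.

\begin{lemma}\label{lem:bounce}
The diagram $G(\tau,k)$ is a ladder.
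\end{lemma}

\begin{proof}
A violation of (L1) in cell $0$ is a $312$ among the first $k$ entries. Now let $i\ge1$, and suppose that $V_i$ consists of rows; the other case is the transpose. A violation of (L1) in cell $i$ is a $231$. The entry in the last row of $V_i$ lies above and to the left of it, giving a $4231$. A violation of (L2) in $V_i$ makes the entries $\beta',\beta,\alpha,\alpha'$ a $4231$.
\end{proof}

\subsection{Splitting a dotted ladder}

A \emph{split} divides each layer into an initial \emph{minus} part $V_i^-$ and a final \emph{plus} part $V_i^+$. An arc is \emph{crossing} if its opener is plus and its closer is minus. A \emph{guard} for a cell is an arc $\lambda$ of that cell such that
\begin{itemize}
\item $\lambda$ encloses every crossing arc of the cell other than itself,
\item no plus vertex precedes $o(\lambda)$ in its layer, and
\item no minus vertex follows $c(\lambda)$ in its layer.
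\end{itemize}
The split is \emph{clean} if no arc has a minus opener and a plus closer, and every cell with a crossing arc has a guard.

\begin{lemma}\label{lem:split}
In a clean split, the crossing arcs of each cell are pairwise nested. Erasing them, and keeping their endpoints as new dots, produces a dotted ladder. The new dots follow the old dots in each minus part and precede them in each plus part.
\end{lemma}

\begin{proof}
The first claim follows from (L1) applied to the guard. Erasing arcs preserves (L1) and (L2). By mirror symmetry, it suffices to consider a new dot $c(\gamma)$, where $\gamma$ is crossing and has guard $\lambda$. The four endpoints of a surviving nested pair have the same sign, so we need only check the spans of minus pairs.

If $c(\beta)<c(\gamma)<c(\beta')$ for such a pair $\beta\subset\beta'$, then $\beta'$ encloses both $\beta$ and $\gamma$. These two arcs are not nested, which contradicts (L1). If $o(\alpha')<c(\gamma)<o(\alpha)$ for such a pair $\alpha\subset\alpha'$, then $o(\alpha)<c(\lambda)$. Hence $\gamma\subset\lambda$, which contradicts (L2). Finally, an old dot after $c(\gamma)$ in the same minus part would lie in the closer span of $\gamma\subset\lambda$.
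\end{proof}

In particular, the erased arcs can be recovered from the new dots. To build clean splits we use the \emph{forward rule}: given $V_i^-$, let $V_{i+1}^-$ be the shortest initial part containing the closers of all arcs opened in $V_i^-$. If this part is nonempty, its last vertex is the closer of an arc opened in $V_i^-$, and that arc is a guard. The \emph{backward rule} is the mirror image, and determines $V_{i-1}^+$ from $V_i^+$.

\subsection{Counting dotted ladders}

Set $x=L^{-1/2}$, and give a dotted ladder with $n$ vertices the \emph{weight} $x^n$. Its \emph{profile} records the number of vertices and the number of dots in each layer. All three theorems rest on the following bound.

\begin{proposition}\label{prop:profile}
The dotted ladders with any given profile have total weight at most $1$.
\end{proposition}

\begin{proof}
Suppose that $N$ dotted ladders have this profile. Say that they have $n$ vertices, all in layers $1,\dots,m$, with $k_j$ dots in layer $j$ and $k$ dots in total. We will glue many of them into a single ladder.

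Choose $D_1,\dots,D_M$ with this profile. For every other integer $s$, let $D_s$ consist only of $k_j$ dots in each layer $j$. Shift each $D_s$ by $s$, concatenate in increasing order of $s$, and keep layers $1,\dots,M+m$. The result $P$ is a dotted ladder with $Mn+mk$ vertices and exactly $k$ dots in each of these layers. Let $h(v)$ be the number of dots preceding $v$ in its layer. An arc $\alpha$ in cell $i$ that comes from $D_s$ satisfies
\begin{equation}\label{eq:h}
h(c(\alpha))\le\sum_{s'\le s}k_{i+1-s'}=\sum_{s'<s}k_{i-s'}\le h(o(\alpha)).
\end{equation}

Build $Q$ in the same way from $M$ further choices. Shift $P$ by one and form $PQ$, still computing $h$ separately in $P$ and in $Q$. For $1\le i\le M+m$ and $1\le j\le k$, add a new arc, of \emph{rank} $j$, from the $j$th last dot in layer $i$ of $Q$ to the $j$th dot in layer $i+1$ of $P$. This uses every dot. The new arcs of a cell are pairwise nested and enclose no old arcs. An old arc $\alpha$ encloses the arc of rank $j$ in its cell exactly when
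\[
j\le h(c(\alpha))\quad\text{if $\alpha$ is in $P$},\qquad\qquad j\le k-h(o(\alpha))\quad\text{if $\alpha$ is in $Q$}.
\]
By (L3), nested old arcs enclose the same new arcs. It follows that (L1) holds.

Suppose that $\alpha\subset\alpha'$ and $\beta\subset\beta'$ violate (L2). If $\alpha$ is old, then $c(\beta)$ lies in a span of $P$ or of $Q$, so it was not a dot. All four arcs then lie in the same factor, which is impossible. The same holds if $\beta$ is old. So $\alpha$ and $\beta$ are new, with ranks $l$ and $j$, say. Since $o(\alpha')<c(\beta)$, the arc $\alpha'$ is in $P$, and \eqref{eq:h} gives
\[
l\le h(c(\alpha'))\le h(o(\alpha'))<j.
\]
Since $c(\beta')>o(\alpha)$, the arc $\beta'$ is in $Q$, and \eqref{eq:h} gives
\[
j\le k-h(o(\beta'))\le k-h(c(\beta'))<l.
\]
This is a contradiction, so we have built a ladder.

Its layer sizes, and the positions occupied by each of the $2M$ chosen diagrams, do not depend on the choices. Distinct choices therefore give distinct ladders, and Lemma~\ref{lem:avoid} yields $N^{2M}\le L^{Mn+mk}$. Letting $M\to\infty$ gives $N\le L^{n/2}$.
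\end{proof}

Call a dotted ladder \emph{anchored} if every nonempty layer $V_i$ with $i\ge2$ ends with a closer, and every nonempty layer $V_i$ with $i\le-1$ begins with an opener. Mirror images of anchored dotted ladders are anchored. The next proof follows McMillan's argument~\cite{mcmillan} for uniquely decodable codes.

\begin{proposition}\label{prop:kraft}
The anchored dotted ladders with given values of $|V_0|$ and $|V_1|$ have total weight at most $1$. In particular, those with at most $n$ vertices have total weight at most $(n+1)^2$.
\end{proposition}

\begin{proof}
Take a finite set of them, of total weight $w$. A concatenation of $r$ members of this set determines its factors. Indeed, the boundaries between factors are known in layers $0$ and $1$, and the forward and backward rules then locate them in all other layers. The number of profiles of these concatenations is bounded by a polynomial in $r$. By Proposition~\ref{prop:profile}, so is $w^r$, and hence $w\le1$.
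\end{proof}

\section{The growth rates of the two involution classes}\label{sec:growth}

We now prove the four inequalities of Theorem~\ref{thm:equal}. The statement about growth rates follows from them immediately.

\subsection{Involutions avoiding the pattern 4231}

For the lower bound, let $\tau\in\Av_n(4231)$ be sum indecomposable. The ladder $G(\tau,1)$ has $2n$ vertices, and by Lemma~\ref{lem:avoid} it defines an involution avoiding $4231$. Each layer after the first ends with the last closer of an arc opened in the previous layer. Thus the involution is sum indecomposable, and it determines the layers and hence $\tau$. Applying this map to each sum component gives $b_n\le|\I_{2n}(4231)|$. Appending a fixed point handles odd lengths.

For the upper bound, let $\pi\in\I_n(4231)$ be sum indecomposable. Put $t_1=1$ and $t_{i+1}=\max\{\pi(v):v\le t_i\}$, a sequence that increases until it reaches $n$. Take $V_1=\{1\}$ and $V_{i+1}=(t_i,t_{i+1}]$. The $2$-cycles that join consecutive layers become arcs. Every other cycle lies within one layer, and its vertices become dots. The last vertex of each nonempty layer after $V_1$ is a closer.

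Fix such a layer, and let $\lambda$ be the arc closed by its last vertex. For each dot $d$ of the layer, the entry $(\pi(d),d)$ lies between the two entries of $\lambda$ both horizontally and vertically. As $\pi$ avoids $4231$, these entries decrease. So $\pi$ reverses the dots of each layer, and the diagram determines $\pi$.

The diagram is a dotted ladder, because each possible violation gives a $4231$. Write $\overline\alpha$ and $\underline\alpha$ for the upper and lower entries of an arc $\alpha$.
\begin{itemize}
\item If $\alpha$ encloses non-nested arcs $\beta$ and $\gamma$, with $\beta$ opening first, use $\overline\alpha,\overline\beta,\overline\gamma,\underline\alpha$.
\item If (L2) fails, use $\overline{\beta'},\overline\beta,\underline\alpha,\underline{\alpha'}$.
\item If a dot $d$ lies in the closer span of $\beta\subset\beta'$, use $\overline{\beta'},\overline\beta,(\pi(d),d),\underline\lambda$.
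\item If a dot $d$ lies in the opener span of $\alpha\subset\alpha'$, use $\overline\lambda,(\pi(d),d),\underline\alpha,\underline{\alpha'}$.
\end{itemize}
It is anchored, with $|V_0|=0$ and $|V_1|=1$. By Proposition~\ref{prop:kraft}, the sum of $x^{|\pi|}$ over all sum indecomposable $\pi\in\I(4231)$ is at most $1$. Removing the first sum component and using induction on $n$ gives $|\I_n(4231)|\,x^n\le1$.

\subsection{Involutions avoiding the pattern 1324}

The lower bound comes from the skew sums $\tau\ominus\tau^{-1}$, as in~\cite{bhpv}, and $\tau\ominus1\ominus\tau^{-1}$, for $\tau\in\Av(1324)$.

For the upper bound, let $a_n$ count the pairs $(\pi,t)$ in which $\pi\in\I_n(1324)$, the entries in $[1,t]^2$ avoid $132$, and no entry lies in $(t,n]^2$. Given any $\pi\in\I_n(1324)$, take the largest $t$ for which the entries in $[1,t]^2$ avoid $132$. If $t<n$, then $\pi(t+1)\le t+1$ and no entry lies in $(t+1,n]^2$, so deleting the cycle of $t+1$ leaves such a pair. Therefore
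\begin{equation}\label{eq:an}
|\I_n(1324)|\le a_n+a_{n-1}+na_{n-2}.
\end{equation}

Call an anchored dotted ladder \emph{balanced} if layers $i+1$ and $1-i$ have the same number of dots for every $i\ge1$. Let $w_n$ be the total weight of the balanced dotted ladders with $n$ vertices.

\begin{proposition}\label{prop:unfold}
We have $a_nx^n\le\sum_{p\ge0}w_{n-2p}\,b_pL^{-p}$.
\end{proposition}

\begin{proof}
Given $(\pi,t)$, let $\sigma$ be the involution formed by the entries in $[1,t]^2$, and let $k$ be its length. Let $\tau$ be the pattern of the entries with values at most $t$, turned upside down. Then $\tau$ avoids $4231$, its first $k$ entries avoid $312$, and $n=2|\tau|-k$. By the symmetry of $\pi$, the pair $(\tau,k)$ determines $(\pi,t)$. Write $\tau=\tau_1\oplus\rho$ and $G=G(\tau,k)$ as in Lemma~\ref{lem:bounce}. It suffices to encode $G$ by a balanced dotted ladder with $2|\tau_1|-k=n-2|\rho|$ vertices. For $k=0$ we use the empty one, so assume that $k\ge1$.

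Name the closers in layer $1$ of $G$ as $y_k<\dots<y_1$, so that $y_v$ is the row of the entry of $\sigma$ with value $v$. Delete $V_0$, and fill layers $0,-1,\dots$ with the mirror image of layers $1,2,\dots$, writing $v^*$ for the image of $v$. Join $y_j^*$ to $y_{\sigma(j)}$ for each $j$. Cell $0$ of the resulting diagram $\widehat G$ is a copy of cell $0$ of $G$. Since $\sigma$ is an involution, $\widehat G$ is its own mirror image. Each of (L1) and (L2) involves only one cell or one layer, so $\widehat G$ is a ladder.

We now split $\widehat G$ in half. Let $s<k$ be maximal such that $\sigma$ has no entry in $[1,s]^2$, so that $\sigma(s+1)\le s+1$. Let $V_1^-$ end at $y_{s+1}$, and split the later layers by the forward rule. Declare $v^*$ to be minus exactly when $v$ is plus. In cell $0$, the opener $y_j^*$ is minus when $j\le s$, and the closer $y_v$ is minus when $v>s$. Thus no arc of this cell goes from minus to plus, and the arc from $y^*_{\sigma(s+1)}$ to $y_{s+1}$ is a guard. The other cells are handled by the forward rule and its mirror image, so the split is clean.

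Erase the crossing arcs, and let $D$ consist of the minus parts. By Lemma~\ref{lem:split}, $D$ is a dotted ladder. It has $2|\tau_1|-k$ vertices. Its mirror image supplies the plus parts, so it determines $\widehat G$ and hence $G$.

For $i\ge2$, a nonempty $V_i^-$ ends with the closer of a surviving arc, by the forward rule. So does a nonempty $V_i^+$, because $V_i$ ends with a closer and no arc goes from minus to plus. Hence $D$ is anchored. For $i\ge1$, the dots in layers $i+1$ and $1-i$ of $D$ count the crossing arcs in cells $i$ and $-i$. These cells are mirror images, so $D$ is balanced.
\end{proof}

Since $b_p\le L^p$, Propositions~\ref{prop:kraft} and~\ref{prop:unfold} give $a_n\le(n+1)^2L^{n/2}$. With \eqref{eq:an}, this completes the proof of Theorem~\ref{thm:equal}.

\section{A lower bound on the growth rate}\label{sec:lower}

By Proposition~\ref{prop:profile}, we can bound $L$ from below by constructing many dotted ladders. As in~\cite{bbep,norton}, we break cells into indecomposable components and control how these interleave.

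\subsection{Templates}

A \emph{block} is a sum indecomposable permutation avoiding $312$. The number of blocks of size $k$ is the Catalan number $C_{k-1}$, and we put
\[
T(z)=\sum_{k\ge1}C_{k-1}z^k=\frac{1-\sqrt{1-4z}}2.
\]
If a cell joins its $j$th opener to its $\sigma(j)$th closer, where $\sigma$ is a sum of blocks, then it satisfies (L1), and each nested pair lies within one block.

A \emph{group} is the set of openers, or the set of closers, of one block. A \emph{host} is a group of size $k\ge1$ with a possibly empty sequence of \emph{guests} in each of its $k-1$ gaps. A guest is a group of the opposite kind whose vertices are consecutive. A \emph{template} $P$ is a sequence of dots and hosts, in which we record only the kinds and sizes of the groups. Let $\kappa(P)$ and $\kappa'(P)$ list the sizes of its closer groups and its opener groups, from left to right. Let $\overline P$ be obtained by exchanging openers with closers.

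Call a host \emph{large} if $k\ge2$. For two adjacent large hosts of opposite kinds, let $r\in\{0,1,2\}$ count how many of the following hold:
\begin{itemize}
\item[(a)] the first host has $k\ge3$ and no guest in its last gap;
\item[(b)] the second host has $k\ge3$ and no guest in its first gap.
\end{itemize}
When the closer host comes first, we allow $2+r$ arrangements of the pair. We may leave it alone, or swap its last closer with its first opener. Under (a), we may instead move the first opener to just before the last two closers. Under (b), we may instead move the last closer to just after the first two openers. No host lies in two such pairs, so $P$ has $\mu(P)=\prod(2+r)$ arrangements, the product being over these pairs.

Every arrangement satisfies (L3). It also satisfies (L2), whose violation requires two groups to alternate as opener, closer, opener, closer. A guest takes part in no alternation. In a rearranged pair, either only one opener precedes the last closer, or only one closer follows the first opener. Once the groups are known, an arrangement determines its template, since the rearranged pairs are exactly the groups whose ranges overlap without containment.

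\subsection{Proof of Theorem~\ref{thm:lower}}

Let $C(\kappa)=\prod_{k\in\kappa}C_{k-1}$. Fix $N$, and consider sequences $P_1,\dots,P_m$ of templates with $N$ vertices each, such that $\kappa'(P_i)=\kappa(P_{i+1})$ with indices taken modulo $m$. Use arrangements of these as layers $1,\dots,m$. Choose the blocks of cells $0,\dots,m-1$ freely, fix blocks for cell $m$, and put the remaining endpoints in layers $0$ and $m+1$. This gives distinct dotted ladders, with at most $(N+1)^{m+2}$ profiles. By Proposition~\ref{prop:profile},
\begin{equation}\label{eq:cycles}
\sum_{P_1,\dots,P_m}\ \prod_{i=1}^m C(\kappa(P_i))\,\mu(P_i)\le(N+1)^{m+2}L^{(m+2)N/2}.
\end{equation}

We symmetrize by taking geometric means, in the manner of Kingman~\cite{kingman}. Define the finite symmetric matrix
\[
\mathbf A(\kappa,\kappa')=\sum_P\sqrt{C(\kappa)\,C(\kappa')\,\mu(P)\,\mu(\overline P)},
\]
where $P$ ranges over the templates with $N$ vertices, $\kappa(P)=\kappa$, and $\kappa'(P)=\kappa'$. The map $(P_1,\dots,P_m)\mapsto(\overline{P_m},\dots,\overline{P_1})$ permutes the sequences in \eqref{eq:cycles} and preserves $\prod_iC(\kappa(P_i))$. By the Cauchy--Schwarz inequality, the trace of $\mathbf A^m$ is therefore at most the left side of \eqref{eq:cycles}. Letting $m\to\infty$ through even values shows that every eigenvalue of $\mathbf A$ is at most $(N+1)L^{N/2}$.

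Put $t=\sqrt3/4$, so that $4T(t^2)=1$, and let $f(\kappa)=\sqrt{C(\kappa)}\prod_{k\in\kappa}2t^k$. The sum of $f(\kappa)^2$ over all $\kappa$ with a given number of parts is $1$. Hence $\|f\|^2\le N+1$ on the index set of $\mathbf A$, and
\[
Z_N:=f^{\mathsf T}\mathbf Af\le(N+1)^2L^{N/2}.
\]
Thus $\sum_NZ_Nz^N$ converges for $0<z<x$.

On the other hand, $Z_N$ is a sum over the templates with $N$ vertices. Each group of size $k$ contributes a factor $2C_{k-1}t^k$, and each adjacent pair of large hosts of opposite kinds contributes $\sqrt{2+r}$. With $u=tz$, the generating functions for the contents of a gap, the hosts of one kind, and the large hosts of one kind are
\[
y=\frac1{1-2T(u)},\qquad S=\frac{2T(uy)}y,\qquad H=S-2u.
\]
The large hosts satisfying (a) contribute $H_1=(H-2u^2y)/y$, as do those satisfying (b). Let $H_0=H-H_1$. Write each factor $\sqrt{2+r}$ as $1+(\sqrt{2+r}-1)$, expand, and keep only the terms in which the selected pairs are disjoint. This gives
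\[
\sum_NZ_Nz^N\ge\sum_{j\ge0}(z+2S+2E)^j,\qquad E=(\sqrt2-1)H_0^2+2(\sqrt3-1)H_0H_1+H_1^2.
\]
So $z+2S+2E<1$ whenever $z<x$. At $z=3/10$, however, we find to six decimal places that
\begin{gather*}
u=0.129904,\qquad y=1.442797,\qquad S=0.346341,\\
H_0=0.060307,\qquad H_1=0.026226,\qquad E=0.004510,
\end{gather*}
and so $z+2S+2E>1.001$. By continuity, $x<3/10$, which is to say $L>100/9$. \qed

\section{Generating functions that are not D-finite}\label{sec:dfinite}

The main step toward Theorem~\ref{thm:dfinite} is the following.

\begin{proposition}\label{prop:decay}
For every constant $B$, we have $w_n=O(n^{-B})$.
\end{proposition}

The idea is that prescribing the number of dots in a layer costs a factor that grows with the room available for dots. We will find a split at which on the order of $\log n$ layers have a prescribed number of dots, each with arbitrarily much room. Three lemmas prepare for this.

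\subsection{Redistributing dots}

A span $[l,r]$ \emph{covers} the vertex $v$ if $l<v\le r$, and $v$ is \emph{exposed} if no span covers it. Every dot is exposed, as is the first vertex of a layer that is not a dot. Any number of dots may be inserted immediately before an exposed vertex.

A \emph{window} of an anchored dotted ladder $D$ is an initial part of a layer $V_i$, with $i\ge2$, that ends with a closer. Let $\varphi(W)$ be the number of exposed vertices in the window $W$. Given windows in distinct layers, the \emph{class} of $D$ consists of all dotted ladders obtained by deleting the dots in these windows and then inserting dots before exposed vertices of the windows. These are all anchored, and all have the same $|V_0|$ and $|V_1|$.

\begin{lemma}\label{lem:dots}
There is a constant $\theta>0$ with the following property. The members of the class that have as many dots as $D$ in every window carry at most a fraction $\prod_W(2\varphi(W))^{-\theta}$ of its weight.
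\end{lemma}

\begin{proof}
The windows are filled independently. Suppose that $W$ has $K$ dots and $F\ge1$ other exposed vertices, so that $\varphi=F+K$. The fraction for $W$ is
\[
\binom{\varphi-1}{K}x^K(1-x)^F.
\]
This is $1-x$ times a binomial probability with $\varphi-1$ trials. It is therefore at most $1-x$ and is also $O(\varphi^{-1/2})$, uniformly in $K$.
\end{proof}

\subsection{Outermost arcs}

An arc is \emph{outermost} if no arc encloses it. Let $\ell=\lceil n^{1/10}\rceil$. An anchored dotted ladder with $n$ vertices is \emph{$\delta$-sparse} if some layer $V_i$, with $i\ge1$, has $\ell$ consecutive vertices of which fewer than $\delta\ell$ are openers of outermost arcs. The next lemma is an insertion argument in the style of Kesten's pattern theorem~\cite{kesten}.

\begin{lemma}\label{lem:sparse}
For some $\delta\in(0,1)$, the $\delta$-sparse dotted ladders with $n$ vertices have total weight $O(n^{-B})$ for every $B$.
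\end{lemma}

\begin{proof}
We can insert a new arc $\varepsilon$ with its opener immediately before any vertex of $V_i$. Among the arcs opened earlier in $V_i$, let $\lambda$ be the one that closes last, and put $c(\varepsilon)$ immediately after $c(\lambda)$. If there is no such arc, put $c(\varepsilon)$ at the start of $V_{i+1}$. Then $\varepsilon$ is outermost, and every arc it encloses is enclosed by $\lambda$. Any violation of (L1), (L2), or (L3) involving $\varepsilon$ would remain a violation with $\lambda$ in its place. So the result is a dotted ladder, and it is anchored.

Fix $i$ and the position of the $\ell$ vertices, which can be done in $O(n^2)$ ways. Let $w$ be the weight of the ladders that are $\delta$-sparse there. Working from left to right, insert arcs before any subset of the $\ell$ vertices. The weights of the outcomes sum to $(1+x^2)^\ell w$, and all inserted arcs are outermost. To reverse the process, it suffices to know the number of insertions and which outermost openers in the enlarged interval are old. By Proposition~\ref{prop:kraft},
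\[
(1+x^2)^\ell\,w\le(3n+1)^2(\ell+1)\sum_{k<\delta\ell}\binom{2\ell}k.
\]
For small $\delta$, the sum is at most $(1+x^2)^{\ell/2}$, and the lemma follows.
\end{proof}

\subsection{Threads}

Let $D$ be anchored, and fix a layer $j\ge1$. For $t\le|V_j|$, \emph{thread} $t$ is the split in which $V_j^-$ consists of the first $t$ vertices, the later layers are split by the forward rule, and the earlier layers are split by the backward rule. It is clean, and its minus parts grow with $t$. Let $D_t$ be the dotted ladder obtained by erasing its crossing arcs. The guards supplied by the two rules are not crossing, so thread $t$ of $D_t$ is the same split.

The ladder $D_t$ is anchored. To see this, suppose that the last vertex of $V_i$, with $i\ge2$, closes a crossing arc. Then $V_i^+$ is empty. If $i>j$, the forward rule says that this arc has a minus opener. If $i\le j$, the backward rule makes $V_{i-1}^+$ empty. Both are contradictions. Likewise, if $i\le-1$ and the first vertex of $V_i$ is plus, the backward rule says that its arc has a plus closer.

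For $i>j$, let $\varphi_i(t)$ be the number of exposed vertices of $D_t$ in $V_i^-$.

\begin{lemma}\label{lem:sunflower}
For each positive integer $A$ there is an $R$, depending only on $A$, with the following property. If $i>j$, then among any $R$ threads with distinct parts $V_i^-$, some thread $t$ has $\varphi_i(t)>A$ or $\varphi_{i+1}(t)>A$.
\end{lemma}

\begin{proof}
Suppose not. Dots are exposed, so each of these threads has at most $2A$ crossing arcs in cells $i-1$ and $i$ together. Let $s=3A+4$. The sunflower lemma of Erd\H os and Rado~\cite{er} says that any sufficiently long list of sets of size at most $2A$ contains $s$ sets such that every element lies in all of them or in at most one. So for large $R$ there are threads $t_1<\dots<t_s$ such that each arc of these two cells is crossing for all of them or for at most one.

For $k<s$, let $v_k$ be the first plus vertex of $V_i$ in thread $t_k$. These vertices are distinct, and they are minus in thread $t_s$. If a span covers $v_k$, then the inner arc of its nested pair is crossing for $t_k$, because no arc goes from minus to plus. The arcs that are crossing for all $s$ threads have been erased in $D_{t_s}$. Hence each span of $D_{t_s}$ covers at most one $v_k$.

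We claim that $D_{t_s}$ has an exposed vertex in $[v_k,v_{k+2}]$ whenever $k+2<s$. If not, cover these vertices by as few spans as possible. At least three are needed, and consecutive spans $[l_1,r_1]$ and $[l_2,r_2]$ satisfy $l_1<l_2\le r_1<r_2$. By (L2), an opener span cannot be followed by a closer span. So two consecutive spans have the same kind. By mirror symmetry we may take them to be the closer spans of $\beta_1\subset\beta_1'$ and $\beta_2\subset\beta_2'$.

If $o(\beta_2)\le o(\beta_1')$, then $\beta_1\subset\beta_2'$. Otherwise $\beta_1'$ encloses both $\beta_1$ and $\beta_2$, and (L1) gives $\beta_1\subset\beta_2\subset\beta_2'$. In either case $[l_1,r_2]$ is itself a span, contradicting minimality. This proves the claim. Applying it to $A+1$ disjoint triples gives $\varphi_i(t_s)>A$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:decay}}

Fix $B$, and let $n$ be large. If $D$ has $K_i$ dots in layer $i$, put $\chi(D)=\prod2(K_i+1)$, the product being over the nonempty layers.

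\textbf{Large $\chi$.} Take all nonempty layers $V_i$ with $i\ge2$ as windows. The resulting classes are disjoint, and those containing a ladder with $n$ vertices have total weight at most $(n+1)^2$. Balanced members of the same class have the same numbers of dots, since these numbers can be read from the layers $i\le0$. Also $\varphi(V_i)\ge K_i+1$.

By Lemma~\ref{lem:dots}, the balanced ladders with $n$ vertices for which the layers $i\ge2$ contribute more than $Y$ to $\chi$ have weight at most $(n+1)^2Y^{-\theta}$. The mirror argument gives the same bound for the layers $i\le-1$. Layers $0$ and $1$ contribute at most $4(n+1)^2$. So for some constant $B_1$, the balanced ladders with $\chi>n^{B_1}$ have weight $O(n^{-B})$.

\textbf{Choosing a thread.} It remains to bound the weight of all anchored $D$ with $n$ vertices and $\chi(D)\le n^{B_1}$. Such a $D$ has at most $m=\lfloor B_1\log_2n\rfloor$ nonempty layers, and their indices lie in $[-m,m+1]$. Some layer $V_j$ therefore has at least $n^{9/10}$ vertices. Taking mirror images, at the cost of a factor of $2$, we may assume that $j\ge1$. By Lemma~\ref{lem:sparse}, we may assume that $D$ is not $\delta$-sparse.

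Suppose that the minus parts of two threads $t<t'$ differ by $d\ge\ell$ vertices in a layer $i\ge j$. At least $\delta d/2$ of these vertices open outermost arcs. An outermost arc is not crossing for $t$, since every crossing arc is enclosed by a guard. The closers of these arcs are thus plus for $t$ and minus for $t'$. So the two minus parts differ by at least $\delta d/2$ vertices in layer $i+1$.

Let $g$ be the largest integer with $(\delta/2)^g\sqrt n\ge\ell$. It is asymptotic to a positive constant times $\log n$. The threads $a\lceil\sqrt n\rceil$, for $1\le a\le n^{1/3}$, then have distinct minus parts in each of the layers $j+1,\dots,j+g$. Fix $A$. In each of these layers, fewer than $R$ of the threads fail the conclusion of Lemma~\ref{lem:sunflower}. Since $Rg<\lfloor n^{1/3}\rfloor$, some thread $t$ fails in none of them. For this thread,
\begin{equation}\label{eq:rich}
\varphi_i(t)>A\quad\text{for at least $g/2$ values of $i>j$.}
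\end{equation}

\textbf{Counting.} Record $j$, $t$, and the numbers $p_i$ and $q_i$ of dots of $D$ in each $V_i^-$ and $V_i^+$. Since $\prod_i(p_i+q_i+1)\le n^{B_1}$, the number of possible sequences $(p_i,q_i)$ is at most
\[
n^{3B_1}\Big(\sum_{p,q\ge0}(p+q+1)^{-3}\Big)^{2m+2}=n^{3B_1}(\pi^2/6)^{2m+2}.
\]
So there are at most $n^{B_2}$ records, where $B_2$ does not depend on $A$.

Fix a record. By Lemma~\ref{lem:split}, the weight-preserving map $D\mapsto D_t$ is then injective. Take as windows of $D_t$ the nonempty parts $V_i^-$ with $i>j$. The forward rule selects the same windows throughout a class, so the classes are again disjoint.

Each erased arc of cell $i-1$ leaves one dot in $V_{i-1}^+$ and one in $V_i^-$. The number of dots of $D_t$ in the window $V_i^-$ is therefore
\[
p_i-q_{i-1}+(\text{the number of dots of $D_t$ in $V_{i-1}^+$}).
\]
This number is determined by the record and the class. By Lemma~\ref{lem:dots}, Proposition~\ref{prop:kraft}, and \eqref{eq:rich}, the ladders with this record have weight at most $(n+1)^2A^{-\theta g/2}$. Summing over records gives $n^{B_2}(n+1)^2A^{-\theta g/2}$, which is $O(n^{-B})$ when $A$ is large enough. \qed

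\subsection{Proof of Theorem~\ref{thm:dfinite}}

Let $J(z)$ be the generating function of the sum indecomposable members $\tau$ of $\Av(4231)$. After a shift, the ladders $G(\tau,1)$ are balanced, with $|V_0|=0$ and $|V_1|=1$. The ladder consisting of one dot in layer $1$ is anchored and is not among them, so Proposition~\ref{prop:kraft} gives $J(1/L)\le1-x$. By Proposition~\ref{prop:decay}, every derivative of $J$ is bounded on $[0,1/L)$. The same is then true of $\sum b_nz^n=1/(1-J(z))$, and so $b_n=O(L^nn^{-B})$ for every $B$. The bound on $|\I_n(1324)|$ now follows from \eqref{eq:an} and Propositions~\ref{prop:unfold} and~\ref{prop:decay}.

Let $F$ be either generating function, and let $r$ be its radius of convergence. Then $r=1/L$ for $\Av(1324)$, and $r=1/\sqrt L$ for $\I(1324)$ by Theorem~\ref{thm:equal}. In both cases every derivative of $F$ is bounded on $[0,r)$.

Suppose that $F$ is D-finite. Its coefficients are exponentially bounded integers, so it is a $G$-function. We use the theorem of Andr\'e, Chudnovsky, and Katz, as stated in~\cite[Section~4.1]{fr}: near any point $r$, a $G$-function is a finite sum of terms
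\[
(r-z)^e\,\log^k(r-z)\,F_{e,k}(r-z),
\]
where $e$ is rational, $k$ is a nonnegative integer, and $F_{e,k}$ is holomorphic at $0$. Expand this sum in the monomials $(r-z)^e\log^k(r-z)$. By Pringsheim's theorem, $F$ is singular at $r$. So some monomial occurs in which $k>0$ or $e$ is not a nonnegative integer. If $e$ is the least exponent of such a monomial, then the derivatives of $F$ of order greater than $e$ are unbounded as $z\to r$. This is a contradiction. \qed

\section{Concluding remarks}

Theorems~\ref{thm:equal} and~\ref{thm:lower} determine the order of the eight growth rates in Table~\ref{table}, with a tie for the largest. In particular, the two ratios plotted at the end of~\cite{bgp}, namely $|\I_n(2413)|/|\I_n(1324)|$ and $|\I_n(2413)|/|\I_n(4231)|$, both tend to $0$. The estimate $\gr(\I(4231))\approx3.477$ of~\cite{bgp} would force $L\approx12.09$, so it cannot hold together with the estimate $L\approx11.60$ of~\cite{cgz}.

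Several questions remain. We have not determined $L$. We have proved decay faster than every power of $n$, but not the stretched exponential forms conjectured in~\cite{bgp,cgz}. The inequality $|\I_n(4231)|\ge|\I_n(1324)|$, which is Conjecture~8 of~\cite{bgp}, is also still open, although the ratio of its two sides is now known to be $e^{o(n)}$.

Finally, the dotted ladders that encode $\I(4231)$ need not be balanced, so Proposition~\ref{prop:decay} does not apply to them. The following statement, which would follow from the asymptotic form conjectured in~\cite{bgp}, would complete Table~\ref{table}.

\begin{conjecture}
The generating function of $\I(4231)$ is not D-finite.
\end{conjecture}

\end{document}
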